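# Solving congruences modulo $p^k$ and equations over the $p$-adic integers in single exponential time

Claude

*Autonomous unpublished manuscript*

## 1. Introduction and statement of results

In this paper we show that the solvability of a system of polynomial equations in $n$ variables over the $p$-adic integers can be decided in time single exponential in $n$, and also in polynomial space. Two results lead to this. The first partitions the solutions of a system of congruences modulo $p^k$ into single exponentially many explicitly parametrized pieces, which also lets one count them. The second says that a single exponential $k$ suffices for a solution modulo $p^k$ to force an exact solution.

Over the reals, single exponential time was achieved in [GrV] and polynomial space in [Ca1]. Those proofs look for critical points, which do not detect $p$-adic solutions. Solvability over $\mathbf Z_p$ has been known to be decidable since [N], and the full theory was decided in [AK] and [Co]. The usual tool is cell decomposition (see [D] and the survey [Cl]), where each elimination of a variable can square the degrees. Greenberg [Gr] showed that sufficiently accurate approximate solutions are close to exact ones, and Birch and McCann [BM] gave an explicit precision that guarantees solvability. The best bounds we know of are in [CK] and [Chi], and they are doubly exponential in $n$.

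Our starting point is an idea used by Greenblatt [G] to estimate the number of solutions of congruences. Instead of resolving a function completely, one stops when a derivative of bounded order in some direction has a known size on the piece at hand. One then works in that direction alone, with the other variables as parameters (see Theorem 2.1 and Lemma 3.1 of [G]). We do this once for each of the $n$ directions. In [G] the order of the derivative comes from the orders of zeroes of certain polynomials, and used repeatedly such a bound would again square the degrees. The main new step, Lemma 3.1 below, shows that modulo $p^k$ the order can instead be bounded in terms of $n$ and $k$.

Throughout, $n\ge 2$, and $f_1,\dots,f_m\in\mathbf Z[x_1,\dots,x_n]$ are nonzero polynomials of degree at most $d\geq 1$ and length at most $M$. The *length* of a polynomial is the largest number of bits in a coefficient. We write $v$ for the $p$-adic valuation with $v(p)=1$, and for a finite system $F$ of polynomials we put $v_F(x)=\min_i v(F_i(x))$. The letter $C$ and all implied constants denote effective absolute constants.

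**Definition 1.1.** A *box* is the image of $(p\mathbf Z_p)^n$ under an injective map whose components lie in $\mathbf Z_p[[t_1,\dots,t_n]]$ and whose Jacobian determinant has constant nonzero absolute value.

**Theorem 1.1.** For every prime $p$ and every $k\ge1$, the set
$$W=\{x\in\mathbf Z_p^n: v_f(x)\ge k\}$$
is a disjoint union of at most $(2pdkm)^{n^C}$ boxes.

**Theorem 1.2.** There are positive integers $\Delta$ and $\Lambda_0$, with $\log_2\Delta\le(2d)^{n^C}M$ and $\Lambda_0\le(2d)^{n^C}$, such that the following hold for every prime $p$.

**a)** If $x\in\mathbf Z_p^n$, $i\ge0$, and $v_f(x)>v(\Delta)+\Lambda_0i$, then the $f_l$ have a common zero $x'\in\mathbf Z_p^n$ with $x'\equiv x \bmod p^{i+1}$.

**b)** The $f_l$ have a common zero in $\mathbf Z_p^n$ if and only if they have one modulo $p^{v(\Delta)+1}$.

Part b) was proved in [Chi] with $\log\Delta\le M(nd)^{2^nn^{O(1)}}$. One exponential is unavoidable: the system $x_1=p$, $x_{l+1}=x_l^d$ $(l<n)$, $x_n^d=0$ is solvable modulo $p^{d^n}$ but not in $\mathbf Z_p$.

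Theorem 1.1 is in the spirit of the $p$-adic Yomdin–Gromov parametrizations of [CCL]. Its point is the bound on the number of pieces. Using zeroes of derivatives as centers goes back to [Co] and [D]. The proof of Theorem 1.2 follows [BM] and [Chi] in applying Hensel's lemma along smooth strata. What is new there is Lemma 2.4, which supplies strata with equations of degree at most $n^{3n}d$.

**Algorithmic consequences.**

**Theorem 1.3.** There is a deterministic algorithm that, given $p$, $k$ and the $f_l$, computes the number of solutions of $f_1\equiv\dots\equiv f_m\equiv0 \bmod p^k$ in time $(2pdkmM)^{n^C}$. This number can also be computed in space $(n\log(2pdkmM))^C$.

For each fixed $n$ the time is polynomial in $p,d,k,m$ and $M$. Earlier counting algorithms treat one variable [DMS], with a better dependence on $p$, curves with separated variables [RRZ], and two variables with bounded degree [CS].

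**Theorem 1.4.** One can decide deterministically in time $(2pdmM)^{n^C}$ whether the $f_l$ have a common zero in $\mathbf Z_p^n$. This problem is in PSPACE, even when $p$ is part of the input and is written in binary.

Applying Theorem 1.4 on each coordinate chart, one decides within the same bounds whether a projective variety, however singular, has a $\mathbf Q_p$-point. We do not treat inequations $g\neq0$, or equivalently points of affine varieties with unbounded denominators. Characteristic zero is used in (3.7), where the order of a derivative appears as a factor, so the proofs do not cover $\mathbf F_p[[t]]$.

## 2. Lemmas on roots and on degrees

We use Hensel's lemma in the following standard form.

**Classical Hensel Lemma.** Let $g=(g_1,\dots,g_c)$ be polynomials over $\mathbf Z_p$, let $x\in\mathbf Z_p^n$, and let $J$ be a $c\times c$ minor of the Jacobian matrix. If $v_g(x)>2v(J(x))$, then $g$ has a zero $x'\in \mathbf Z_p^n$ with $v(x'-x)\ge v_g(x)-v(J(x))$. The same holds at $x=0$ for power series over $\mathbf Z_p$.

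The next lemma plays the role that Thom's lemma has in the coding of real roots [CR]. Write $F^{[i]}=F^{(i)}/i!$.

**Lemma 2.1.** Let $F$ be a polynomial in one variable over $\overline{\mathbf Q}_p$ of degree $D\ge1$, and let $\alpha\ne\beta$. Then for some $i\le D$,
$$0\ne|F^{[i]}(\beta)-F^{[i]}(\alpha)|\ge D^{-1}|F^{[i]}(\alpha)|.$$

**Proof.** Let $g(t)=F(\alpha+(\beta-\alpha)t)-F(\alpha)$, and let $\|\cdot\|$ be the largest absolute value of a coefficient. We first treat the case $F(\alpha)=0$. The falling factorials $t^{\underline i}$ form a basis of $\mathbf Z[t]$, and the difference operator sends $t^{\underline i}$ to $i\,t^{\underline{i-1}}$. Since $g(0)=0$, this gives $\|g(t+1)-g(t)\|\ge\|g\|/D$. The coefficient of $t^i$ in $g(t+1)-g(t)$ is $(\beta-\alpha)^i(F^{[i]}(\beta)-F^{[i]}(\alpha))$, and in $g$ it is $(\beta-\alpha)^iF^{[i]}(\alpha)$. A largest coefficient of the difference gives the required $i$. The hypothesis $F(\alpha)=0$ cannot be dropped, so it is to be read as part of the statement. The lemma is applied only to roots $\alpha$. $\square$

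Call a computation *fast at scale $S$* if it is performed by logspace-uniform Boolean circuits of size $S^{O(1)}$ and depth $(\log S)^{O(1)}$. It can then be done in time $S^{O(1)}$, and also in space $(\log S)^{O(1)}$ by [Bo]. By [BCP], [BGH] and [BCH], the following operations are fast on data of size $S^{O(1)}$:

- integer division;
- iterated sums and products of integers, dense polynomials and matrices;
- characteristic polynomials and matrix inverses;
- greatest common divisors in $\mathbf Q[y]$.

**Lemma 2.2.** Let $P_1,\dots,P_n\in\mathbf Z[x]$ have degree at most $D$ and length at most $h$, and let $K\ge1$. A computation that is fast at scale $(2DhpK)^{n^2}$ produces a list of points of $\mathbf Z^n$ with the following property. Every common zero of the $P_i$ in $\mathbf Z_p^n$ with nonzero Jacobian determinant is congruent modulo $p^K$ to a point of the list.

**Proof.** It suffices to make a list for each coordinate $x_l$ and take the product of the lists.

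We first reduce to one variable by the perturbation of [Ca2]. Let $\omega$ be an indeterminate. Replacing a factor $x_i^{D+1}$ of a monomial by $\omega P_i$ lowers its degree in $x$. Doing this once in each monomial where it is possible defines a linear map. Its $(nD+1)$st power rewrites each $x_lx^\alpha$ with $\alpha\in[0,D]^n$ in terms of the monomials with exponents in $[0,D]^n$. Let $\chi(\omega,y)$ be the characteristic polynomial of the resulting matrix. If $\zeta$ solves the equations $x_i^{D+1}=\omega P_i$, then $(\zeta^\alpha)$ is an eigenvector, so $\chi(\omega,\zeta_l)=0$.

A nondegenerate zero of the $P_i$ is the constant term of such a solution in $\mathbf Q_p[[\omega^{-1}]]^n$. Its $l$th coordinate is therefore a root of the leading coefficient of $\chi$ with respect to $\omega$. Let $F\in\mathbf Z[y]$ be the squarefree part of this coefficient, of degree $D_1$ and length $h_1$. We may assume $D_1\ge1$, and we must list the roots of $F$ in $\mathbf Z_p$.

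By Liouville's inequality there is $T=(2D_1h_1)^{O(1)}$ exceeding the valuation of every nonzero $F^{[i]}(\beta)$ with $\beta$ a root of $F$. Let $s$ be minimal with $p^s>D_1$. Consider the following disjoint balls in $\overline{\mathbf Q}_p$:
$$\{v(y)\ge T\},\qquad\{v(y-p^eu)\ge e+s\}\quad(0\le e<T,\ 0<u<p^s,\ p\nmid u).$$
Number them starting from 1. Let $c_i(\beta)$ be the number of the ball containing $F^{[i]}(\beta)$, or 0 if there is none. By Lemma 2.1, a root $\alpha\in\mathbf Z_p$ has a vector $(c_i(\alpha))$ different from that of every other root.

Take the least prime $q$ exceeding both $D_1^2$ and the number of balls. A nonzero polynomial of degree at most $D_1$ has at most $D_1$ roots modulo $q$. So for some $0\le\lambda<q$ the integer
$$w(\beta)=\sum_{i=0}^{D_1}(\lambda^i\bmod q)\,c_i(\beta)$$
takes its value $z=w(\alpha)$ at no other root. All its values lie in $[0,B]$, where $B=(D_1+1)q^2$. Let $L_z\in\frac1{B!}\mathbf Z[y]$ be the Lagrange polynomial equal to 1 at $z$ and 0 at the other integers of $[0,B]$. Then
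$$\alpha=\sum_{F(\beta)=0}\beta\,L_z(w(\beta)).\tag{2.1}$$

If $y$ has degree at most $D_1$ over $\mathbf Q_p$, the indicator function of $\{v(y-c)\ge e\}$ differs from
$$\Big(1+\big(p\,((y-c)/p^e)^{2D_1}\big)^{K+B+h_1}\Big)^{-1}$$
by a number of valuation at least $K+B+h_1$. Since $v(B!)\le B$ and $v(\beta)\ge-h_1$, substituting these approximations in (2.1) changes the sum by a multiple of $p^K$. The sum then becomes the trace of an explicit rational function of the companion matrix of $F$. We compute it for all $(\lambda,z)$ in parallel. We reduce the results lying in $\mathbf Z_p$ modulo $p^K$, inverting denominators by Newton iteration. $\square$

We turn to degrees. For an ideal $I\subset\mathbf Q[x]$, let $I_{\le\mu}$ be the space of its elements of degree at most $\mu$. The following lemma and its Hilbert function proof are in the line of [CP]. We include an argument for the form we need.

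**Lemma 2.3.** Let $\mathfrak q\subset\mathbf Q[x]$ be a prime of height $c\ge1$ that is minimal over an ideal generated in degrees at most $\mu$. Then $\mathfrak q_{\le n^2\mu}$ generates the maximal ideal of $\mathbf Q[x]_{\mathfrak q}$.

**Proof.** Choose linear combinations $F_1,\dots,F_c$ of the generators over which $\mathfrak q$ is minimal. Put $e=n-c$ and $\delta=\deg\mathfrak q$. After a generic linear change of variables we have $x=(u_1,\dots,u_e,y_1,\dots,y_c)$, and the residue field of $\mathfrak q$ has degree $\delta$ over $\mathbf F=\mathbf Q(u)$. Then $B=\mathbf Q[x]_{\mathfrak q}/(F_1,\dots,F_c)$ is a finite dimensional quotient of $\mathbf F[y]$.

We claim that $B$ is spanned by the monomials in $y$ of degree at most $c\mu$. Write
$$F_i(y)-F_i(y')=\sum_la_{il}(y,y')(y_l-y_l'),\qquad \deg a_{il}<\mu,$$
and let $\beta=\det(a_{il})\in B\otimes_{\mathbf F} B$. By [SS, §3], for a finite dimensional algebra $k[[y]]/(F_1,\dots,F_c)$ the map $\lambda\mapsto(1\otimes\lambda)\beta$ from the dual space to the algebra is bijective. Over $\overline{\mathbf F}$, our $B$ is a product of such algebras. The components of $\beta$ joining different factors vanish, because $(y_l-y'_l)\beta=0$ by Cramer's rule. So the map is bijective for $B$ too, and this proves the claim.

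Let $\nu=n^2\mu$. Let $I$ be the ideal of $\mathbf Q[x]_{\mathfrak q}$ generated by $\mathfrak q_{\le\nu}$, and let $\rho$ be its colength. The quotient by $I$ is a quotient of $B$, so it has an $\mathbf F$-basis of $\rho\delta$ monomials of degree at most $c\mu$. Their products with the monomials in $u$ of degree at most $\nu-c\mu$ are $\mathbf Q$-independent modulo $I$. Having degree at most $\nu$, they are independent modulo $\mathfrak q$ as well. Chardin's bound [Cha] says that $\dim \mathbf Q[x]_{\le\nu}/\mathfrak q_{\le\nu}\le\delta\binom{\nu+e}e$. Therefore
$$\frac1\rho\ge\binom{\nu-c\mu+e}e\Big/\binom{\nu+e}e\ge\Big(1-\frac c{n^2}\Big)^e\ge1-\frac{ce}{n^2}\ge\frac34 .$$
Hence $\rho=1$. $\square$

The bound in the next lemma does not depend on the degree of $\mathfrak p$.

**Lemma 2.4.** Let $\delta=n^{3n}d$, and let $\mathfrak p\subset\mathbf Q[x]$ be any prime containing the $f_l$. Then there are an integer $\nu\le\delta$ and a prime $\mathfrak q\subset\mathfrak p$ of some height $c$, containing the $f_l$, with the following property. Every basis of $\mathfrak p_{\le\nu}$ contains elements $g_1,\dots,g_c\in\mathfrak q$ having a $c\times c$ Jacobian minor $J$ with $J\notin\mathfrak p$ and $\deg J\le\delta$.

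**Proof.** Let $\mu_i=n^{3i}d$, and let $c_i$ be the least height of a prime lying between $\mathfrak p_{\le\mu_i}$ and $\mathfrak p$. Since $1\le c_0\le\dots\le c_n\le n$, we have $c_i=c_{i+1}=c$ for some $i<n$. Let $\mathfrak q$ realize $c_{i+1}$. Then $\mathfrak q$ is minimal over $\mathfrak p_{\le\mu_i}$, and
$$\mathfrak q_{\le\mu_{i+1}}=\mathfrak p_{\le\mu_{i+1}}.\tag{2.2}$$
Put $\nu=n^2\mu_i$. By Lemma 2.3, any basis of $\mathfrak p_{\le\nu}$ contains a regular system of parameters $g_1,\dots,g_c$ of $\mathbf Q[x]_{\mathfrak q}$. By the Jacobian criterion, some minor $J$ is not in $\mathfrak q$. Its degree is at most $n\nu=\mu_{i+1}$, so by (2.2) it is not in $\mathfrak p$. $\square$

Finally we record the height bounds we need. Components always mean components over $\mathbf Q$.

**Lemma 2.5.** Let $F$ be a system of integer polynomials in $n$ variables of degree at most $D\ge2$ and length at most $h$, with complex zero set $Z(F)$.

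**a)** Suppose an integer polynomial $q$ satisfying the same bounds vanishes on $Z(F)$. Then $aq^\nu$ lies in the ideal of $\mathbf Z[x]$ generated by $F$, for some positive integers $a,\nu$ with $\nu\le D^{O(n)}$ and $\log a\le D^{O(n)}h$.

**b)** If $V$ is a component of $Z(F)$ and $\mu\le D$, then $I(V)_{\le\mu}$ has a basis of integer polynomials of length at most $D^{O(n^3)}h$.

**Proof.** We may assume the members of $F$ are linearly independent. Part a) is the arithmetic Nullstellensatz [KPS, Theorem 1], applied to $F$ and $1-zq$, followed by the substitution $z=1/q$.

For b), let $\mathrm{Ch}(u_0,\dots,u_e)$ be the primitive Chow form of $V$. By the arithmetic Bézout inequality [KPS, §§1.2 and 2.2], its degree is at most $(n+1)D^n$ and its length is at most $D^{O(n)}h$. At a general point of $\{\mathrm{Ch}=0\}$, the vector $\nabla_{u_0}\mathrm{Ch}$ represents the point of $V$ lying on the hyperplanes $u_0,\dots,u_e$. So a polynomial $g$, with degree $\mu$ homogenization $\tilde g$, vanishes on $V$ exactly when $\tilde g(\nabla_{u_0}\mathrm{Ch})=w\cdot\mathrm{Ch}$ for some polynomial $w$. This is a linear system in the $D^{O(n^3)}$ coefficients of $g$ and $w$, and Cramer's rule gives the bound. $\square$

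## 3. Proofs of Theorems 1.1, 1.2, 1.3, and 1.4

Let $A=\mathbf Z_p[[t_1,\dots,t_n]]$. For an integer $\lambda\ge0$, let $A_\lambda=\{g\in\mathbf Q_p[[t]]:g(p^\lambda t)\in A\}$. This is a ring whose units are the elements with unit constant term, and each $\partial/\partial t_l$ maps it into $p^{-\lambda}A_\lambda$. Comparing coefficients gives the following fact.
$$\text{If } g\in p^{-r}A_\lambda \text{ has integral coefficients in degrees less than } r, \text{ then } g\in A_{\lambda+1}.\tag{3.1}$$

Fix the parameters
$$Q=C_0n^4k,\qquad r_j=Q^j,\qquad\ell=\lfloor\log_p(2r_n)\rfloor,\qquad\sigma=6n+18+2\ell,\qquad N=k+n\sigma .$$
Since $\ell\le1+n\log_2Q$, we can choose the absolute integer constant $C_0$ so that $10nN\le Q$.

**The construction at a point.** Fix $a\in W$. For $0\le j\le n$ we construct an $n$-tuple $U^j$ of rational functions over $\mathbf Q$ that are local coordinates at $a$. We also construct a finite list $H_j\supset H_{j-1}$ of rational functions and, for $j\geq 1$, a member $E_j$ of $H_j$.

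Put $R_j=\mathbf Q[x][E_1^{-1},\dots,E_j^{-1}]$. Let $\Psi_j(t)$ be the formal power series map with $\Psi_j(0)=a$ and $U^j(\Psi_j(t))=U^j(a)+t$. The following properties will hold.

**(P1)** $E_j\in R_{j-1}$, $E_j(a)$ is a $p$-adic unit, and $H_j\subset R_j$. Each $U^j_l$ equals $p^{-w}h$ with $h\in H_j$ and $0\le w\le N$. For $l>j$ we have $U_l^j=p^{-k-j\sigma}x_l$.

**(P2)** $\det(\partial U^j/\partial x)=\kappa_jE_1\cdots E_j$, where $\kappa_j\in\mathbf Q$ and $-n(k+j\sigma)\le v(\kappa_j)\le0$.

**(P3)** Each function added to the list at stage $j\ge1$ has the form $p^{-w}\partial^{[\gamma]}h$, with $h\in H_{j-1}$, $|\gamma|\le2r_j$, and $w\le2r_jN+1$. Here $\partial^{[\gamma]}=\frac1{\gamma!}(\partial/\partial U^{j-1})^\gamma$.

**(P4)** $h\circ\Psi_j\in A$ for all $h\in H_j$.

By (P2), the derivations $\partial/\partial U^j_l$ preserve $R_j$. We begin with
$$U^0=p^{-k}x,\qquad H_0=(x_1,\dots,x_n,\,p^{-k}f_1,\dots,p^{-k}f_m).$$
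Then $\Psi_0=a+p^kt$, and (P4) holds because $a\in W$.

Suppose stages $0,\dots,j-1$ have been constructed. We will stretch $\Psi_{j-1}$ in the $j$th direction as far as possible. The next lemma says that only derivatives of order at most $r_j$ can obstruct this.

**Lemma 3.1.** Let $b_0\ge0$ be an integer, and let $\tilde\Psi(t)=\Psi_{j-1}(t_1,\dots,p^{-b_0}t_j,\dots,t_n)$. Suppose that for every $h\in H_{j-1}$ the series $h\circ\tilde\Psi$ has integral coefficients in degrees at most $r_j$. Then $h\circ\tilde\Psi\in A_{n+1}$ for every $h\in H_{j-1}$.

**Proof.** Write $r=r_j$, and let $P$ be the Taylor polynomial of $\tilde\Psi$ of degree $r$. Since the $x_l$ are in the list, $P\in A^n$. For $h\in H_{j-1}$, the series $h\circ P$ agrees with $h\circ\tilde\Psi$ through degree $r$, so it is integral in those degrees.

Let $P'$ be the Jacobian matrix of $P$, and let $\kappa=\det P'(0)$. By (P2), $0\le v(\kappa)\le nN\le r$. In degrees less than $r$, the series $\kappa^{-1}\det P'$ agrees with
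$$\kappa^{-1}\det\tilde\Psi'=\prod_{i<j}\frac{E_i(a)}{E_i\circ\tilde\Psi},$$
which is integral in those degrees. By (3.1), $\kappa^{-1}\det P'$ is a unit of $A_1$.

We now show by induction on $i\le j-1$ that
$$h\circ P\in A_{i+1}\quad\text{for all }h\in H_i.\tag{3.2}$$
For $i=0$ we have $h\circ P\in p^{-k}A$, so (3.1) applies.

Assume (3.2) for $i-1$, and let $Z$ be the Jacobian matrix of $U^{i-1}\circ P$. By (P1), its entries lie in $p^{-N-n}A_i$. By (P2), $\det Z$ is $\kappa_{i-1}\kappa$ times a unit of $A_i$, and $v(\kappa_{i-1}\kappa)\le nN$. So the entries of $Z^{-1}$ lie in $p^{-(n-1)(N+n)-nN}A_i$. The chain rule then shows, for $g\in R_{i-1}$, that
$$g\circ P\in p^{-B}A_i\quad\Longrightarrow\quad(\partial g/\partial U_l^{i-1})\circ P\in p^{-B-3nN}A_i .$$
Also $v(\gamma!)\le|\gamma|$. Thus by (P3), a function $h$ added at stage $i$ satisfies $h\circ P\in p^{-B}A_i$ with
$$B=2r_iN+1+2r_i(3nN+1)\le10nNr_i\le r_{i+1}\le r .$$
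Now (3.1) gives (3.2) for $i$.

It remains to pass from $P$ back to $\tilde\Psi$. Let $\Theta$ be $U^{j-1}\circ P-U^{j-1}(a)$ with its $j$th component multiplied by $p^{b_0}$, so that $P=\tilde\Psi\circ\Theta$. Then $\Theta(t)-t$ has only terms of degree greater than $r$, and by (3.2) the components of $\Theta$ lie in $p^{-N}A_j$. Since $r\ge N+j+1$, the map $\Theta_*(t)=p^{-j-1}\Theta(p^{j+1}t)$ lies in $A^n$. It is tangent to the identity, so its inverse lies in $A^n$ too. Hence for $h\in H_{j-1}$,
$$(h\circ\tilde\Psi)(p^{j+1}t)=(h\circ P)\big(p^{j+1}\Theta_*^{-1}(t)\big)\in A.\qquad\square$$

We now carry out stage $j$. Put $s=2n+4$ and $\phi(\gamma)=s\max(0,|\gamma|-r_j)$, so that $\phi(\gamma+\alpha)\le\phi(\gamma)+s|\alpha|$. Call a pair $(h,\gamma)$ *admissible* if $h\in H_{j-1}$, $\gamma_j\ge1$, and $|\gamma|\le2r_j$. Order these pairs by position in the list and then lexicographically. Define
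$$b=\min_{(h,\gamma)\text{ admissible}}\frac{v(\partial^{[\gamma]}h(a))+\phi(\gamma)}{\gamma_j},\qquad b_0=\lfloor b\rfloor.\tag{3.3}$$
The number $\partial^{[\gamma]}h(a)$ is the coefficient of $t^\gamma$ in $h\circ\Psi_{j-1}$, so (P4) gives $b\ge0$. Let $\epsilon_j$ be the $j$th unit vector. The pair $(x_j,\epsilon_j)$ gives $b\le N$.

We claim that
$$v(\partial^{[\gamma]}h(a))\ge b\gamma_j-\phi(\gamma)\quad\text{for all }h\in H_{j-1}\text{ and all }\gamma.\tag{3.4}$$
For $|\gamma|\le2r_j$ this follows from (3.3) and (P4). In particular, Lemma 3.1 applies with our $b_0$. It shows that the left side of (3.4) is at least $b_0\gamma_j-(n+1)|\gamma|\ge b\gamma_j-(n+2)|\gamma|$. For $|\gamma|>2r_j$ we have $\phi(\gamma)\ge(n+2)|\gamma|$, so the claim follows.

Let $(h^*,\gamma^*)$ be the first pair attaining the minimum in (3.3), and let $e=v(\partial^{[\gamma^*]}h^*(a))$. Then $0\le e\le2r_jN$, and the triple $(h^*,\gamma^*,e)$ determines $b$. For each admissible pair define a *test function*
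$$T_{h,\gamma}=p^{-w}\partial^{[\gamma]}h.\tag{3.5}$$
Here $w$ is the least integer with $w>b\gamma_j-\phi(\gamma)$ if $(h,\gamma)$ precedes $(h^*,\gamma^*)$, and the least integer with $w\ge b\gamma_j-\phi(\gamma)$ otherwise. Each $T_{h,\gamma}(a)$ is integral. Put
$$E_j=T_{h^*,\gamma^*}=p^{-e}\partial^{[\gamma^*]}h^*,\qquad G_j=p^{b_0+1-e}\partial^{[\gamma^*-\epsilon_j]}h^*.\tag{3.6}$$
Form $H_j$ by adding $G_j$ and all the test functions to $H_{j-1}$. Set $U^j_j=p^{-\sigma}G_j$, and $U^j_l=p^{-\sigma}U_l^{j-1}$ for $l\ne j$.

Properties (P1) and (P3) are immediate. We also have
$$\partial G_j/\partial U_j^{j-1}=p^{b_0+1}\gamma_j^*E_j.\tag{3.7}$$
This gives the formula in (P2), with $\kappa_j=p^{b_0+1-n\sigma}\gamma^*_j\kappa_{j-1}$, and the lower bound on $v(\kappa_j)$. The upper bound will follow from (P4), which implies $\Psi_j\in A^n$.

To prove (P4), we first check that $h\circ\tilde\Psi\in A_{s+1}$ for all $h\in H_j$. For $h\in H_{j-1}$ this follows from (3.4). By (3.4) again, the coefficient of $t^\alpha$ in $(\partial^{[\gamma]}h)\circ\tilde\Psi$ has valuation at least
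$$b(\gamma_j+\alpha_j)-\phi(\gamma+\alpha)-b_0\alpha_j\ \ge\ b\gamma_j-\phi(\gamma)-s|\alpha| .$$
For a test function the resulting bound is $-1-s|\alpha|$, and the constant term is integral. For $G_j$ the bound is $b_0+1-b-s|\alpha|\ge-s|\alpha|$. This completes the check.

Thus $\hat\Psi(t)=\tilde\Psi(p^{s+1}t)$ satisfies $h\circ\hat\Psi\in A$ for all $h\in H_j$. Let $g=G_j\circ\hat\Psi$. By (3.7), $\partial g/\partial t_j(0)$ has valuation $\mu=s+2+v(\gamma_j^*)\le s+2+\ell$. Our choice of $\sigma$ gives $\sigma-s-1\ge2\mu+1$. Put $\theta_l=p^{\sigma-s-1}t_l$ for $l\ne j$, and $\theta_j=p^{\mu+1}z$. Then
$$p^{-2\mu-1}\big(g(\theta)-g(0)-p^\sigma t_j\big)$$
lies in $\mathbf Z_p[[t,z]]$, vanishes at the origin, and has a unit as its coefficient of $z$. It therefore has a root $z(t)\in A$ with $z(0)=0$. With this root, $U^j(\hat\Psi(\theta))=U^j(a)+t$. So $\Psi_j=\hat\Psi\circ\theta$, and (P4) follows. This completes the construction.

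**Proof of Theorem 1.1.** Call the sequence of the $n$ triples $(h^*,\gamma^*,e)$ the *type* of $a$. It determines all the rational functions above. Let $B(a)=\Psi_n((p\mathbf Z_p)^n)$.

By (P1) and (P4), composition with $\Psi_n$ maps $R_n$ into $A[1/p]$. So every $h\in R_n$ is regular at each point $a'=\Psi_n(t)$ of $B(a)$, and $h(a')=(h\circ\Psi_n)(t)$. In particular $U^n(a')=U^n(a)+t$, so $\Psi_n$ is injective. Each $E_j(a')$ is a unit, so by (P2) the set $B(a)$ is a box. Its Haar measure is
$$|B(a)|=p^{-n+v(\kappa_n)}.\tag{3.8}$$

All members of $H_n$ are integral at $a'$. For the members of $H_0$, this says that $a'\in W$. Moreover $a'$ has the same type as $a$. Indeed, suppose their first $j-1$ triples agree. The test functions (3.5) are integral at $a'$ and $E_j(a')$ is a unit. So at $a'$ the minimum (3.3) is again $b$, and it is first attained at the same pair.

The map $\Psi_n$ belonging to $a'$ is therefore $\Psi_n(t+\,\cdot\,)$, and $B(a')=B(a)$. Thus the sets $B(a)$ partition $W$.

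It remains to count them. Each stage multiplies the size of the list by at most $Q^{O(n^2)}$. Hence $|H_j|\le mQ^{O(n^3)}$, and there are at most $m^nQ^{O(n^4)}$ sequences of triples.

Next we bound degrees. Suppose the members of $H_{j-1}$ are written as quotients of integer polynomials of degree at most $d_{j-1}$ and length at most $M_{j-1}$, with denominators not vanishing at points of the given type. Let $h\in H_{j-1}$. By Cramer's rule, $\partial/\partial U_l^{j-1}=q^{-1}\xi_l$, where the polynomial vector fields $\xi_l$ and the polynomial $q$ have degree $O(nd_{j-1})$. We may take $q$ to be a multiple of the denominator of $h$ that does not vanish at points of this type. For a polynomial $F$,
$$\frac{\partial}{\partial U_l^{j-1}}\,\frac F{q^i}=\frac{q\,\xi_lF-iF\,\xi_lq}{q^{i+2}}.\tag{3.9}$$
Applying this at most $2r_j$ times, we can take $d_j=O(nr_jd_{j-1})$ and $M_j=(pr_jd_j)^{O(1)}M_{j-1}$. Therefore
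$$d_n\le dQ^{O(n^2)},\qquad M_n\le(pdQ)^{O(n^3)}M.\tag{3.10}$$

We have $U_l^n=p^{-n_l}G_l$ with $n_l=(n-l+1)\sigma$, and $G_l(a)\in\mathbf Z_p$. So each box has exactly one point, its *center*, at which
$$G_l=z_l\in\{0,1,\dots,p^{n_l+1}-1\}\qquad(1\le l\le n).\tag{3.11}$$
Since $p^\sigma\le4p^{6n+18}Q^{2n}$, there are $(pQ)^{O(n^3)}$ choices of $(z_l)$. By (P2), the center is a nondegenerate zero of the system obtained by clearing denominators in (3.11). Each such system has at most $d_n^n$ nondegenerate zeros, by Bézout's theorem. Multiplying these counts gives at most $(2pdkm)^{O(n^5)}$ boxes. $\square$

**Proof of Theorem 1.2.** Let $X=Z(f)$, $\delta=n^{3n}d$, and $D=\delta^n$. We build a forest of irreducible subvarieties of $X$. Its roots are the components of $X$. For a vertex $V$, we apply Lemma 2.4 to $\mathfrak p=I(V)$, obtaining polynomials $g_V=(g_1,\dots,g_c)$, a minor $J_V$, and a variety $L_V=Z(\mathfrak q)$. Then $V\subset L_V\subset X$, and $L_V$ is a component of $Z(g_V)$. The children of $V$ are the components of $V\cap Z(J_V)$, which have dimension $\dim V-1$.

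By Bézout's inequality, every vertex has degree at most $\delta^{n-\dim V}\le D$. Every component $Y$ of a set $Z(g_V)$ also has degree at most $D$. A variety of degree at most $D$ is cut out by polynomials of degree at most $D$; see [H].

For each of these varieties $V$, and likewise for each $Y$, let $F_V$ be a union of integer bases of the spaces $I(V)_{\le\mu}$ for $\mu\le D$. Then $Z(F_V)=V$. We take $g_V$ from $F_V$, and we write $v_V$ for $v_{F_V}$. A child of $V$ is a component of $Z(F_V,J_V)$. So by Lemma 2.5 b), the bases can be chosen so that lengths grow by a factor of at most $D^{O(n^3)}$ in each generation. All lengths are then at most $D^{O(n^4)}M$. The number of varieties involved is $D^{O(n^2)}$.

We apply Lemma 2.5 a) in two ways. First, let $F$ be $f$ or one of the systems $(F_V,J_V)$. The set $Z(F)$ has at most $D^n$ components $V'$. With a new variable $\lambda$, the polynomial
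$$q=\prod_{V'}\sum_l\lambda^lF_{V',l}(x)$$
vanishes on $Z(F)\times\mathbf C$. So $aq^\nu$ lies in the ideal generated by $F$ in $\mathbf Z[x,\lambda]$. Gauss's lemma in $\lambda$ gives, for all $x\in\mathbf Z_p^n$,
$$v_F(x)\le v(a)+\nu\sum_{V'}v_{V'}(x).\tag{3.12}$$

Second, let $Y\ne L_V$ be a component of $Z(g_V)$. A point of $Z(g_V)$ where $J_V\neq0$ is smooth, so it lies on only one component. Hence $J_V$ vanishes on $V\cap Y$, and for another integer $a$,
$$\min(v_V(x),v_Y(x))\le v(a)+\nu\,v(J_V(x)).\tag{3.13}$$

We may use a single $\nu\le D^{O(n^2)}$ throughout. Let $\Delta_0$ be the product of all the integers $a$. It does not depend on $p$, and $\log\Delta_0\le D^{O(n^4)}M$. Put
$$\Lambda=\nu D^n+3,\qquad \Lambda_0=\Lambda^{2n+1},\qquad \Delta=\Delta_0^{\Lambda_0}.$$
Since $D\le(2d)^{O(n^3)}$, these satisfy the stated bounds.

Let $\tau=v(\Delta_0)+i$. We claim that if a vertex $V$ of dimension $e$ satisfies $v_V(x)>\Lambda^{2e+2}\tau$, then $X$ has a point $x'\in\mathbf Z_p^n$ with $v(x'-x)>i$. We use induction on $e$. Let $\eta=\Lambda^{2e+1}\tau$.

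Suppose $v(J_V(x))>\eta$. Apply (3.12) to $F=(F_V,J_V)$. It shows that $V$ has a child $V'$ with $v_{V'}(x)>\Lambda^{2e}\tau$, and the induction hypothesis applies. In particular this case cannot occur when $e=0$.

Suppose instead that $v(J_V(x))\le\eta$. Since $v_V(x)>(\nu+3)\eta$, Hensel's lemma gives a zero $x'$ of $g_V$ with $v(x'-x)>(\nu+2)\eta\ge i$. Then $v(J_V(x'))\le\eta$, and
$$v_V(x')>(\nu+2)\eta\ge v(\Delta_0)+\nu\,v(J_V(x')).$$
By (3.13), $x'$ lies on no component $Y\ne L_V$. Hence $x'\in L_V\subset X$, which proves the claim.

The hypothesis of part a) is $v_f(x)>\Lambda^{2n+1}\tau$. By (3.12), some root $V$ of the forest then has $v_V(x)>\Lambda^{2n}\tau$. Since $\dim V\le n-1$, the claim gives part a). Part b) is the case $i=0$. $\square$

**Proof of Theorems 1.3 and 1.4.** Let $S=(2pdkmM)^{n^C}$ with $C$ large. We show that the counting problem is fast at scale $S$.

First, for all sequences of triples in parallel, compute numerators and denominators of the functions in $H_1,\dots,H_n$. Formula (3.9) is linear in $F$, so each derivative $\partial^{[\gamma]}h$ comes from one iterated matrix product. By (3.10), this takes $n$ rounds of fast computation. A sequence that is not the type of any point only produces superfluous candidates below.

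Next apply Lemma 2.2, with $K=3nN+1$, to all the systems (3.11). Discard the resulting points that are not in $W$. For each remaining point $y$, compute its type from (3.3), which takes $n$ further rounds. The center of $B(y)$ is $\Psi_n(t)$, where
$$t_l=p^{-n_l}(z_l-G_l(y))$$
and $z_l$ is the residue of $G_l(y)$ modulo $p^{n_l+1}$. Let $K_0=2nN+1$, and keep $y$ only if every $v(t_l)\ge K_0$. A point that is kept is congruent modulo $p^{K_0}$ to the center of its box.

Conversely, let $a$ be a center. The Jacobian determinant of its map $\Psi_n$ has valuation at most $nN$. By Hensel's lemma, every $y$ with $v(y-a)\ge K_0$ equals $\Psi_n(t)$ for some $t$ with $v(t)\ge v(y-a)-nN$. This has two consequences. Distinct centers are incongruent modulo $p^{K_0}$. And the listed point congruent to $a$ modulo $p^K$ lies in $B(a)$ and is kept.

So after deleting repetitions modulo $p^{K_0}$, we have exactly one point in each box, together with its type. By (3.8), the number of solutions modulo $p^k$ is the sum of $p^{nk-n+v(\kappa_n)}$ over these points. This proves Theorem 1.3.

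For Theorem 1.4, take $k=(2d)^{n^C}M+1$, with $C$ an integer as in Theorem 1.2, so that $k>v(\Delta)$. There is a zero in $\mathbf Z_p^n$ exactly when the count of Theorem 1.3 is nonzero. Since $\log k$ is polynomial in $n$, $\log d$ and $\log M$, the time and space bounds follow. The encoding of the input does not affect membership in PSPACE: sparse polynomials, or polynomials given by circuits, reduce to quadratic systems by introducing a new variable for each intermediate result. $\square$
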